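\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.2cm]{geometry}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Anisotropic one-dimensional symmetry]{One-dimensional symmetry of solutions\\ to anisotropic diffusion equations:\\ the critical dimensions in De Giorgi's conjecture}
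\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bounded entire solutions of
$$\dv\{H(\na u)\,\na_\xi H(\na u)\}=u^3-u\quad\mbox{in }\RR^N,$$
where $H$ is a smooth uniformly elliptic norm. For every such $H$, minimizers are one-dimensional when $N\le3$, and monotone minimizers are one-dimensional when $N\le4$. In particular, De Giorgi's conjecture holds up to dimension $4$ under the usual limit condition.

Both thresholds are optimal. For an explicit family of norms we construct a minimizer in $\RR^4$ and a strictly monotone minimizer in $\RR^5$ which are not one-dimensional. Thus the anisotropic De Giorgi conjecture fails from dimension $5$ on, and the Euclidean critical dimensions $7$ and $8$ are replaced by $3$ and $4$.

The symmetry results follow from an anisotropic version of Savin's flatness theorem, valid in all dimensions. Its proof compares the interface with an almost minimizer of the anisotropic perimeter, and is short also in the Euclidean case.
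\end{abstract}

\keywords{Symmetry, Finsler Laplacian, De Giorgi conjecture, anisotropic minimal surfaces}
\maketitle

\section{Introduction}

Two problems have shaped the study of symmetry for semilinear elliptic equations. One is the radial symmetry of positive solutions in balls, established by Gidas--Ni--Nirenberg \cite{GNN}. The other is the one-dimensional symmetry of monotone entire solutions of the Allen--Cahn equation, conjectured by De Giorgi \cite{DeG}. It is natural to ask what remains of them when the Euclidean length of the gradient is replaced by an arbitrary norm, so that rotations and reflections are lost.

For the first problem, Dipierro--Poggesi--Valdinoci \cite{DPV} showed that, for a wide class of nonlinearities, the Euclidean statement persists with Wulff balls in place of round ones. Their method is to prove that the level sets solve a variational problem for the anisotropic perimeter. Here we pursue the same principle for the second problem. The outcome is different: the Euclidean statement does not persist, and we find the exact dimension at which it breaks down.

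Let us recall the Euclidean picture. The conjecture was proved by Ghoussoub--Gui \cite{GG} for $N=2$ and by Ambrosio--Cabr\'e \cite{AC} for $N=3$. Savin \cite{Sa} proved that minimizers are one-dimensional for $N\le7$, and settled the conjecture for $N\le8$ under a limit condition; see \cite{Wa} for another proof. Counterexamples are due to del Pino--Kowalczyk--Wei \cite{DKW} for $N\ge9$ and, for minimizers, to Liu--Wang--Wei \cite{LWW} for $N\ge8$.

The Liouville-type technique of \cite{GG,AC} extends to many quasilinear equations in dimensions $2$ and $3$, see \cite{DG,FSV}. Savin's theorem was extended to the isotropic $p$-Laplacian in \cite{VSS} and to anisotropic nonlocal operators in \cite{DSV}. Gradient bounds and rigidity results for Finsler operators can be found in \cite{CFV}. For anisotropic minimal surfaces the critical dimensions are known. Minimizing boundaries in $\RR^3$ and entire minimal graphs in $\RR^4$ are flat \cite{SSA,Si}, while Morgan \cite{Mo} found a singular minimizing cone in $\RR^4$ and Mooney--Yang \cite{MY2} found a nonflat entire graph in $\RR^5$.
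\bigskip

We now describe the setting. Throughout, $H$ is a norm on $\RR^N$, $N\ge2$, which is smooth away from the origin and \emph{uniformly elliptic}, that is, the Hessian of $H^2$ is positive definite in $\RR^N\setminus\{0\}$. We set $W(t):=(1-t^2)^2/4$ and consider weak solutions of
\begin{equation}\label{eq}
\Delta_Hu:=\dv\{H(\na u)\,\na H(\na u)\}=W'(u),\qquad |u|\le1 .
\end{equation}
The associated energy is
$$J(u;\Omega):=\int_\Omega j(u)\,dx,\qquad j(u):=\tfrac12H(\na u)^2+W(u).$$
A function $u\in H^1_\loc(\RR^N;[-1,1])$ is a \emph{minimizer} if it minimizes $J$ in every ball, for its own boundary values. It is \emph{one-dimensional} if it depends only on $\langle x,e\rangle$ for some unit vector $e$. De Giorgi's conjecture asks whether entire solutions with
\begin{equation}\label{mon}
\pa_Nu>0
\end{equation}
are one-dimensional. The limit condition mentioned above is
\begin{equation}\label{lim}
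\lim_{x_N\to\pm\infty}u(x',x_N)=\pm1\quad\mbox{for every }x'\in\RR^{N-1}.
\end{equation}

Our first result holds in every dimension.

\begin{thm}[Asymptotically flat minimizers]\label{thm:flat}
Let $u$ be a minimizer. Suppose that, for some sequence $R_i\to\infty$, the sets $R_i^{-1}\{u>0\}$ converge in $L^1_\loc(\RR^N)$ to a half-space. Then $u$ is one-dimensional.
\end{thm}

In low dimensions the flatness assumption is automatically satisfied.

\begin{thm}[Symmetry for every norm]\label{thm:low}
An entire solution $u$ of \eqref{eq} is one-dimensional in each of the following cases:
\begin{enumerate}[(a)]
\item $N\le3$ and $u$ is a minimizer;
\item $N\le4$ and $u$ is a minimizer with $\pa_Nu\ge0$;
\item $N\le4$ and $u$ satisfies \eqref{mon} and \eqref{lim}.
\end{enumerate}
\end{thm}

The dimensions in (a) and (b) cannot be increased. For $N\ge4$, we write $\xi=(\xi',\xi'',\xi''')\in\RR^2\times\RR^2\times\RR^{N-4}$ and set
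\begin{equation}\label{norm}
H(\xi):=\Big[\big(|\xi'|^q+|\xi''|^q+|\xi'''|^q\big)^{2/q}+\ve|\xi|^2\Big]^{1/2}.
\end{equation}
This norm is smooth and uniformly elliptic when $q\ge 2$ is an even integer and $\ve>0$.

\begin{thm}[Failure of symmetry]\label{thm:counter}
Let $H$ be given by \eqref{norm}, where $q$ is a large even integer and $\ve>0$ is small in dependence on $q$.
\begin{enumerate}[(i)]
\item If $N\ge4$, there is a minimizer which is not one-dimensional.
\item If $N\ge5$, there is a minimizer which satisfies \eqref{mon} and is not one-dimensional.
\end{enumerate}
\end{thm}

This loss of four dimensions cannot be produced by a small smooth perturbation of the Laplacian:

\begin{cor}[Almost Euclidean norms]\label{cor:eucl}
If $H$ is close enough to the Euclidean norm in $C^3(\mathbb S^{N-1})$, then Theorem~\ref{thm:low} holds with $N\le7$ in (a), and with $N\le8$ in (b) and (c).
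\end{cor}

\begin{rem}[On the limit condition]{\rm
Theorem~\ref{thm:counter}(ii) disproves the conjecture in its original form, which does not involve \eqref{lim}, and shows that Theorem~\ref{thm:low}(b) is optimal. We do not prove that our example satisfies \eqref{lim}, although \cite{MY2} suggests that such examples exist in $\RR^5$. Neither do we treat monotone solutions in $\RR^4$ which are not minimizers.}
\end{rem}

To our knowledge, Theorem~\ref{thm:flat} for non-Euclidean norms, the case $N=4$ of Theorem~\ref{thm:low}, and Theorem~\ref{thm:counter} are new. We claim no novelty for $N\le3$, which is within reach of the technique of \cite{AC}.

Let us comment on the proofs. Theorem~\ref{thm:flat} does not follow the routes of \cite{Sa,Wa}. The main step is Proposition~\ref{prop:approx}: in any ball of radius $R$, the set $\{u>0\}$ differs, by a volume of order $R^{N-1/2}$, from an almost minimizer of the anisotropic perimeter with mean curvature at most $R^{-3/2}$. This set is chosen by penalization, in the spirit of \cite{CL}. Both errors are a power of $R$ below the natural scale, so the regularity theory for sets yields a power decay of the flatness. As in \cite{DSV}, such a decay suffices to start the sliding method.

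For Theorem~\ref{thm:counter} we write down mean convex hypersurfaces approaching Morgan's cone, in the spirit of \cite{BDG,MY1}, and turn them into barriers for \eqref{eq}; compare \cite{LWW}. To pass from $\RR^4$ to $\RR^5$ we adapt the continuity argument of Jerison--Monneau \cite{JM}.
\bigskip

Section~\ref{sec:prel} fixes the notation and lists the standard properties of \eqref{eq}. Section~\ref{sec:ingr} contains a maximum principle, a sliding lemma and the barriers. Section~\ref{sec:per} deals with minimizers of the anisotropic perimeter and with the approximation of $\{u>0\}$. The main results are proved in Section~\ref{sec:proofs}.

\section{Preliminaries and setting}\label{sec:prel}

We set $n:=N-1$, and $B_r(x)$ denotes a Euclidean ball. Unless otherwise stated, the constants $c,C>0$ depend only on $N$ and $H$.

The map $\cA(\xi):=H(\xi)\na H(\xi)$ is Lipschitz and strongly monotone. Its differential is $0$-homogeneous and smooth away from the origin. Setting $D\cA(0):=\mathrm{Id}$, we thus have
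\begin{equation}\label{DA}
|D\cA(\xi+\eta)-D\cA(\xi)|\le C|\eta|/|\xi|\quad\mbox{for }\xi\ne0 .
\end{equation}

Signed distances are taken with respect to the dual norm $H_0(x):=\sup_{\xi\neq0}\langle x,\xi\rangle/H(\xi)$. They satisfy $H(\na d)=1$ a.e.\ in $\{d\ne0\}$. On a $C^2$ hypersurface with unit normal $\nu$, the anisotropic principal curvatures $\kappa_1,\dots,\kappa_n$ are the eigenvalues of the differential of $\na H(\nu)$. If $x$ is a nearest point to $y$, then $y=x+t\na H(\nu(x))$, where $|t|$ is the distance. At such a pair $(x,t)$ we have $1+t\kappa_i\ge0$ for all $i$, and the Jacobian of the map $(x,t)\mapsto y$ is
\begin{equation}\label{jac}
H(\nu)\prod_i(1+t\kappa_i)\le H(\nu)\exp\Big(t\sum_i\kappa_i\Big).
\end{equation}
In a tubular neighborhood, with $d$ increasing in the direction of $\nu$,
\begin{equation}\label{lapd}
\Delta_Hd=\sum_i\frac{\kappa_i}{1+d\kappa_i}.
\end{equation}

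The profile $g(t):=\tanh(t/\sqrt2)$ satisfies $(g')^2=2W(g)$ and $g''=W'(g)=-\sqrt2\,gg'$. We set
$$c_0:=\int_\RR (g')^2=\int_{-1}^1\sqrt{2W}.$$

The following facts are standard; see \cite{GT} for the elliptic estimates.

\begin{enumerate}[(S1)]
\item Solutions of \eqref{eq} satisfy uniform interior $C^{1,\alpha}$ estimates. In balls and cylinders with Lipschitz boundary data, they satisfy uniform H\"older estimates up to the boundary. Limits of minimizers are minimizers.

\item The difference of two solutions solves a linear uniformly elliptic equation in divergence form with bounded coefficients. The corresponding inequality holds for a solution and a locally Lipschitz subsolution. Hence the strong comparison principle is valid. Moreover, if $\pa_eu\ge0$ in a domain, then either $\pa_eu>0$ or $\pa_eu\equiv0$, by the Harnack inequality for difference quotients.

\item Let $u_1,u_2$ minimize $J(\cdot\,;\Omega)$, with finite energy, in a ball or cylinder $\Omega$, for boundary data $\varphi_1\le\varphi_2$. Then $\min(u_1,u_2)$ and $\max(u_1,u_2)$ are minimizers too. By (S2), either $u_1<u_2$, or $u_1\equiv u_2$, or $u_1>u_2$ in $\Omega$. The first case occurs if $\varphi_1\not\equiv\varphi_2$.

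\item A minimizer satisfies $J(u;B_r(x))\le Cr^n$ for $r\ge1$. Moreover, there is $r_0$ such that, for $r\ge r_0$ and either choice of sign,
$$\pm u(x)\ge-\tfrac34\quad\Longrightarrow\quad|\{\pm u>0\}\cap B_r(x)|\ge cr^N .$$
These are the density estimates of Caffarelli--C\'ordoba \cite{CC}. For energies comparable to the standard one, see \cite{PV,DFV}.

\item Solutions with \eqref{mon} and \eqref{lim} are minimizers \cite{AAC}. Indeed, by sliding the vertical translates of $u$ and using (S2), one sees that any minimizer in a ball with boundary datum $u$ equals $u$. The nonconstant one-dimensional minimizers are exactly the functions $g((\langle x,e\rangle-t_0)/H(e))$, since periodic profiles violate the energy bound in (S4).
\end{enumerate}

\section{Additional ingredients for the proof of the main results}\label{sec:ingr}

We say that two numbers lie \emph{in the same well} if both belong to $[3/4,1]$ or both belong to $[-1,-3/4]$.

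\begin{lem}[Maximum principle in the wells]\label{lem:wells}
Let $u_1,u_2$ be entire solutions of \eqref{eq}. Suppose that $u_1(x)$ and $u_2(x)$ lie in the same well whenever $u_1(x)>u_2(x)$. Then $u_1\le u_2$.
\end{lem}

\begin{proof}
Let $v:=(u_1-u_2)^+$, which is bounded and Lipschitz. We test the difference of the equations with $ve^{-\delta|x|}$. Since $W''\ge1/2$ in the wells, we get
$$c\int\big(|\na v|^2+v^2\big)e^{-\delta|x|}\le C\delta\int v|\na v|\,e^{-\delta|x|}.$$
For small $\delta$ this forces $v\equiv0$.
\end{proof}

In particular, comparing with the constants $\pm1$, we see that the \emph{interface}
$$\Gamma:=\{|u|\le3/4\}$$
of an entire solution is nonempty unless $u\equiv\pm1$.

\begin{lem}[Sliding]\label{lem:slide}
Let $u$ be an entire solution of \eqref{eq} with $\Gamma\neq\varnothing$, and let $e'$ be a unit vector. Suppose that, for some $T>0$,
\begin{equation}\label{cone}
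u(x+te')>\tfrac34\quad\mbox{and}\quad u(x-te')<-\tfrac34\qquad\mbox{for all }x\in\Gamma,\ t\ge T.
\end{equation}
Then $\pa_{e'}u\ge0$.
\end{lem}

\begin{proof}
Let $u^t:=u(\cdot+te')$. Suppose that $t\ge2T$ and $u(x)>u^t(x)$. If the segment $[x,x+te']$ misses $\Gamma$, the two values lie in the same well. If it meets $\Gamma$, then \eqref{cone} gives $u(x)<-3/4$ or $u^t(x)>3/4$, with the same conclusion. By Lemma~\ref{lem:wells}, $u\le u^t$ for $t\ge2T$.

Let $t_0\ge0$ be the smallest number such that $u\le u^t$ for all $t\ge t_0$, and suppose that $t_0>0$. Let $\mathcal N:=\{\dist(\cdot,\Gamma)\le t_0\}$. We claim that
$$\inf_{\mathcal N}\,(u^{t_0}-u)>0.$$
Otherwise, for suitable $x_i\in\Gamma$, the functions $u(x_i+\cdot)$ converge to a solution $\bar u$ with $\bar u\le\bar u^{t_0}$ and with equality at some point. By (S2), $\bar u$ is periodic in the direction $e'$. But \eqref{cone} gives $\pm\bar u(\pm te')\ge3/4$ for $t\ge T$, a contradiction.

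Since $u$ is Lipschitz, $u<u^t$ in $\mathcal N$ for all $t<t_0$ close to $t_0$. For $x\notin\mathcal N$, the segment $[x,x+te']$ misses $\Gamma$. Lemma~\ref{lem:wells} then gives $u\le u^t$, against the definition of $t_0$. Hence $t_0=0$.
\end{proof}

In the rest of this section $N=4$. We write $x=(y,z)\in\RR^2\times\RR^2$, $a:=|y|$, $b:=|z|$, and
$$w(x):=\frac{a^2-b^2}{(a^2+b^2)^{1/4}} .$$
This function is homogeneous of degree $3/2$. Away from the origin it is smooth and has no critical points.

\begin{lem}[Mean convex leaves]\label{lem:leaves}
Let $H$ be as in \eqref{norm}, with $q$ large and $\ve$ small in dependence on $q$. Then
$$k:=\dv\big(\na H(\na w)\big)\ge c\,w\,|x|^{-5/2}\quad\mbox{in }\{w>0\}.$$
\end{lem}

\begin{proof}
The function $k$ is homogeneous of degree $-1$. It is odd under the exchange of $y$ and $z$, so it vanishes on $\{w=0\}$. Its restriction to $\mathbb S^3$ depends continuously on $\ve\ge0$ in the $C^1$ norm. Therefore it suffices to consider $\ve=0$.

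Let $\sigma:=b/a\in(0,1)$. We have
$$w_a=\frac{a(3a^2+5b^2)}{2|x|^{5/2}},\qquad w_b=-\frac{b(5a^2+3b^2)}{2|x|^{5/2}},\qquad \tau:=-\frac{w_b}{w_a}=\sigma\,\frac{5+3\sigma^2}{3+5\sigma^2}.$$
Writing $\sigma=e^{-\ell}$ and $\tau=e^{-\vartheta(\ell)}$, we find
$$\vartheta'=1-\frac{32\sigma^2}{15+34\sigma^2+15\sigma^4}\in\Big[\frac12,1\Big],\qquad\vartheta(0)=0,\qquad\vartheta'(0)=\frac12 .$$
In particular $\vartheta\le\ell\le2\vartheta$.

Moreover, $\na H(\na w)=(Z_1\,y/a,\ Z_2\,z/b)$, with $Z_1=(1+\tau^q)^{1/q-1}\in[1/2,1]$ and $Z_2=-\tau^{q-1}Z_1$. Thus $k=\pa_aZ_1+Z_1/a+\pa_bZ_2+Z_2/b$. Since
$$\frac{dZ_1}{d\tau}=\tau\,\frac{dZ_2}{d\tau}=-\frac{(q-1)\tau^{q-1}}{1+\tau^q}\,Z_1,\qquad\frac{d\tau}{d\sigma}=\frac{\tau\vartheta'}{\sigma},$$
we obtain
$$\frac{ak}{Z_1}=1-\frac{\tau^{q-1}}{\sigma}\Big[1+(q-1)\,\vartheta'\,\frac{1-\sigma\tau}{1+\tau^q}\Big].$$
Set $Y:=(q-3)\vartheta$. Then $\tau^{q-1}/\sigma\le e^{-Y}$ and $1-\sigma\tau\le3\vartheta$, whence
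$$\frac{ak}{Z_1}\ge1-e^{-Y}(1+\gamma Y),\qquad\gamma:=\frac{3(q-1)}{q-3}\,\frac{\vartheta'}{1+\tau^q}.$$

If $Y\ge3$ and $q\ge9$, then $\gamma\le4$, and the right-hand side is at least $1-13e^{-3}>0$.

If $Y\le3$, then $\vartheta'\to1/2$ and $\tau^q/e^{-Y}=\tau^3\to1$ uniformly as $q\to\infty$. For large $q$ we thus have $\gamma\le\frac85(1+e^{-Y})^{-1}$, and so
$$1-e^{-Y}(1+\gamma Y)\ge\frac{2\sinh Y-\frac85Y}{1+e^Y}\ge cY .$$
In both cases $ak\ge c(1-\sigma)$. This proves the claim, since $w|x|^{-3/2}=(1-\sigma^2)/(1+\sigma^2)$. The case $b=0$ follows by continuity.
\end{proof}

We denote by $d_0$ the signed distance from the cone $\{w=0\}$, positive in $\{w>0\}$.

\begin{lem}[Barriers]\label{lem:barrier}
Let $H$ be as in Lemma~\ref{lem:leaves}. There are $\la_0$ and smooth functions $U_\la$ on $\RR^4$, depending continuously on $\la\ge\la_0$, such that:
\begin{enumerate}[(i)]
\item $\Delta_HU_\la\ge W'(U_\la)$ in the weak sense;
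\item $U_\la<g(d_0)$;
\item $U_\la$ is positive somewhere, while on any given ball $U_\la<-1$ for large $\la$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho:=(\la^2+|x|^2)^{1/2}$, and let $d$ be the signed distance from $\Sigma_\la:=\{w=\la^{3/2}\}$, positive in $\{w>\la^{3/2}\}$. The constants below do not depend on $\la$, which is assumed to be large.

On $\Sigma_\la$ we have $|x|\ge\la$. By the homogeneity of $w$, the function $d$ is therefore smooth in $\{|d|<c\rho\}$, with $|D^id|\le C_i\rho^{1-i}$ for $i\ge1$. In this region, let $k:=\sum\kappa_i$ and $m:=\sum\kappa_i^2$, both evaluated at the nearest point of $\Sigma_\la$. Then $|D^im|\le C_i\rho^{-2-i}$. By \eqref{lapd} and Lemma~\ref{lem:leaves},
\begin{equation}\label{expd}
\Delta_Hd=k-md+O(d^2\rho^{-3}),\qquad k\ge c\la^{3/2}\rho^{-5/2}.
\end{equation}

{\emph{Step 1: the inner barrier.}} Define $\psi$ by $\psi(0)=0$ and
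$$\psi'(t)=-g'(t)^{-2}\int_t^\infty s\,g'(s)^2\,ds .$$
Then $\psi'$ is even, $|\psi'|+|\psi''|\le C(1+|t|)$, and
\begin{equation}\label{psi}
\psi''-2\sqrt2\,g\,\psi'=t .
\end{equation}
In $\{|d|\le2\rho^{1/8}\}$ we set $\zeta:=d+m\psi(d)$ and $V:=g(\zeta)$. Then
\begin{equation}\label{resid}
\Delta_HV-W'(V)=g'(\zeta)\Big[\Delta_H\zeta-\sqrt2\,g(\zeta)\big(H(\na\zeta)^2-1\big)\Big].
\end{equation}
Since $1+d^2\le C\rho^{1/4}$, we have $\zeta=d+O(\rho^{-7/4})$ and
$$\na\zeta=(1+m\psi')\na d+O(\rho^{-11/4}),\qquad D^2\zeta=D^2d+m\psi''\,\na d\otimes\na d+O(\rho^{-11/4}),$$
where $|m\psi'|+|m\psi''|\le C\rho^{-15/8}$. Using \eqref{DA} and $\langle D\cA(\na d)\na d,\na d\rangle=1$, we deduce that
$$H(\na\zeta)^2-1=2m\psi'+O(\rho^{-11/4}),\qquad\Delta_H\zeta=\Delta_Hd+m\psi''+O(\rho^{-11/4}).$$
By \eqref{expd} and \eqref{psi}, the bracket in \eqref{resid} equals $k+O(\rho^{-11/4})$. Hence
\begin{equation}\label{inner}
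\Delta_HV-W'(V)\ge g'(\zeta)\,\rho^{-5/2}.
\end{equation}

{\emph{Step 2: the global barrier.}} Let $\chi:=\chi_0(d/\rho^{1/8})$, where $\chi_0\in C_c^\infty((-2,2);[0,1])$ equals $1$ on $[-1,1]$. We set
$$U_\la:=\chi V+(1-\chi)\operatorname{sign}d-\rho^{-3}.$$
Since $\cA(\na U_\la)$ is locally Lipschitz, it is enough to check (i) almost everywhere.

Where $|d|\ge\rho^{1/8}$, the function $\chi(V-\operatorname{sign}d)$ and its first two derivatives are $O(\rho^{-4})$. Thus $|\Delta_HU_\la|\le C\rho^{-4}$ and $W'(U_\la)\le-\rho^{-3}$, which gives (i).

Where $|d|<\rho^{1/8}$, we have $U_\la=V-\rho^{-3}$ and $|D^2V|\le C|\na V|$. So \eqref{DA} gives $|\Delta_HU_\la-\Delta_HV|\le C\rho^{-4}$. By \eqref{inner}, for some $t\in[V-\rho^{-3},V]$,
$$\Delta_HU_\la-W'(U_\la)\ge g'(\zeta)\rho^{-5/2}+W''(t)\rho^{-3}-C\rho^{-4}.$$
If $|V|\ge9/10$, then $W''(t)\ge1$. Otherwise $g'(\zeta)\ge c$ and $W''(t)\ge-1$. This proves (i).

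To prove (ii), note that $d\le d_0$ everywhere. Where $|d|\ge\rho^{1/8}$ we thus have $U_\la\le g(d)+C\rho^{-4}-\rho^{-3}<g(d_0)$. In the remaining region, the bound $|\na w|\le C|x|^{1/2}$ shows that the nearby points of $\{w\ge\la^{3/2}\}$ are at distance at least $c\la^{3/2}\rho^{-1/2}$ from the cone. Hence $d_0\ge d+c\la^{3/2}\rho^{-1/2}\ge\zeta$, and (ii) follows.

Finally, $U_\la=\pm1-\rho^{-3}$ where $\pm d\ge2\rho^{1/8}$, and $d\le-c\la$ on any given ball when $\la$ is large. This gives (iii).
\end{proof}

\section{Minimizers of the anisotropic perimeter}\label{sec:per}

For a set $G$ of locally finite perimeter, let $P_H(G;A):=\int_{A\cap\pa^*G}H(\nu)\,d\cH^n$. We call $G$ a \emph{$\Lambda$-minimizer} in an open set $\Omega$ if
$$P_H(G;A)\le P_H(G';A)+\Lambda|G\sd G'|\quad\mbox{whenever }G\sd G'\Subset A\Subset\Omega,\ A\mbox{ open}.$$
A \emph{minimal set} is a $0$-minimizer in $\RR^N$. As usual, such sets are taken to be open, with $\pa G$ equal to the support of the perimeter measure. A boundary point is \emph{regular} if $\pa G$ is a $C^1$ hypersurface near it, and \emph{singular} otherwise.

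We use the following results. For (R1)--(R4) see \cite{Bo,SSA,DM}; (R5) is the theorem of Solomon--White \cite{SW}.

\begin{enumerate}[(R1)]
\item A sequence of $\Lambda_i$-minimizers with $\Lambda_i\to0$ subconverges in $L^1_\loc$ to a $0$-minimizer, and the boundaries converge locally in the Hausdorff sense. The norms may also vary, provided that they converge in $C^3(\mathbb S^n)$.

\item There is $\ve_0>0$ with the following property. Let $G$ be an $\ve_0$-minimizer in $B_1(x)$, and let $\Pi$ be a half-space with $\dist(x,\pa\Pi)\le\ve_0$ and $|(G\sd\Pi)\cap B_1(x)|\le\ve_0$. Choose coordinates such that $\Pi=\{y_N<0\}$ and $x$ lies on the $y_N$-axis. Then, in $\{|y'|<1/2,\ |y_N|<1/2\}$, the set $G$ is the subgraph of a function $h$ with $\|h\|_{C^{1,1/2}}\le1/4$. The same $\ve_0$ works for all norms in a $C^3$ neighborhood of $H$.

\item The boundary of a minimal set is smooth near its regular points. The singular set is closed and $\cH^{N-3}$-negligible, and it is empty if $N\le3$.

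\item Let $G$ be a local minimizer of $\int_{\pa^*G}\phi H(\nu)\,d\cH^n+\int_Gf$, with $\phi>0$ smooth and $f\in C^1$. Then $|\pa G|=0$, and the blow-ups of $G$ at boundary points are minimal sets whose boundary contains the origin. If one of them is a half-space, then $\pa G$ is of class $C^2$ near that point.

\item If an $n$-varifold is stationary for $P_H$, and its support lies on one side of a hyperplane and meets it, then the support contains the hyperplane.
\end{enumerate}

Rescaling the estimate in (R2), we obtain the following principle.
\begin{enumerate}
\item[(P)] Let $F$ be a minimal set with $0\in\pa F$. If $F/R_i$ satisfies the assumptions of (R2) in $B_1$ along a sequence $R_i\to\infty$, then $F$ is a half-space. This is the case if some blow-down of $F$ is regular at the origin.
\end{enumerate}
By (R3) and (P), minimal sets with nonempty boundary are half-spaces when $N\le3$.

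The next two lemmas are essentially known. For the first see \cite{Y}, and the proof of the second follows ideas of Simon \cite{Si}. We prove them in the form that we need.

\begin{lem}[Half-space property]\label{lem:half}
If the boundary of a minimal set $F$ is nonempty and lies in a half-space, then $F$ is a half-space.
\end{lem}

\begin{proof}
In suitable coordinates, a blow-down $F'$ satisfies $0\in\pa F'\subset\{x_N\ge0\}$. By (R5), $\pa F'$ contains $L:=\{x_N=0\}$. Almost every point of $L$ is regular, and near such a point $\pa F'$ coincides with $L$. The difference between the varifold of $\pa F'$ and that of $L$ is thus a stationary varifold in $\{x_N\ge0\}$ whose support does not contain $L$. By (R5) again, this support misses $L$. So $F'$ is regular at the origin, and (P) applies.
\end{proof}

\begin{lem}[Monotone minimal sets]\label{lem:bern}
Let $F\subset\RR^4$ be a minimal set with $\pa F\neq\varnothing$ and $F+te_4\subset F$ for all $t>0$. Then $F$ is a half-space.
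\end{lem}

\begin{proof}
The assumptions pass to blow-downs. By (P), it therefore suffices to show that $F$ has no singular points.

As $t\to+\infty$, the sets $F\mp te_4$ converge to minimal sets $F^\pm$, with $F^-\subset F\subset F^+$. These are cylinders over minimal sets in $\RR^3$, for the restriction of $H$. If one of them is a half-space, Lemma~\ref{lem:half} applies. So we may suppose that $F^+=\RR^4$ and $F^-=\varnothing$. Then, by (R1), the part of $\pa F$ lying over any bounded subset of $\RR^3$ is bounded. Hence the projection $S\subset\RR^3$ of the singular set is closed, and $\cH^1(S)=0$ by (R3).

On the regular set, $-\nu_4$ is a nonnegative solution of the Jacobi equation. If it vanishes at a point, it vanishes on the whole connected component $M$ of that point, so that $e_4$ is tangent to $M$. The projection of $M$ has positive $\cH^2$ measure. Thus some vertical line through $M$ misses the singular set, and it is then contained in $M$. This contradicts the boundedness just noted. Hence $\nu_4\neq0$ at all regular points.

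By monotonicity, every vertical line meets $\pa F$ in a compact interval. This interval is a single point, since otherwise it would contain a regular point with $\nu_4=0$. So $\pa F$ is the graph of a continuous function $f$, which is smooth outside $S$. Since $F$ has locally finite perimeter and $\cH^2(S)=0$, we have $f\in W^{1,1}_\loc(\RR^3)$. By minimality,
$$\dv\big(\na\Psi(\na f)\big)=0\quad\mbox{weakly in }\RR^3,$$
where $\Psi(p):=H(p,-1)$ is strictly convex and has bounded gradient.

Almost every sphere with a given center misses $S$. Near such a sphere, $f$ is Lipschitz with some constant $L$. For small $h\in\RR^3$, the function $(f(\cdot+h)-f-L|h|)^+$ vanishes near the sphere. We use it as a test function, in the enclosed ball, for the difference of the equations of $f(\cdot+h)$ and $f$. By strict convexity it vanishes in that ball. Hence $f$ is locally Lipschitz, and therefore smooth.
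\end{proof}

We now come to the link between \eqref{eq} and the perimeter.

\begin{prop}[Approximation by almost minimizers]\label{prop:approx}
Let $u$ be a minimizer and $E:=\{u>0\}$. For every $x_0\in\RR^N$ and $R\ge C$ there is an $R^{-3/2}$-minimizer $G$ in $B_R(x_0)$ such that
$$|(E\sd G)\cap B_R(x_0)|\le CR^{N-1/2}.$$
\end{prop}

\begin{proof}
Let $x_0=0$. We fix a smooth positive nonincreasing function $\phi_0$ on $[0,\infty)$ which equals $1$ on $[0,3]$, decays exponentially, and satisfies $|\phi_0'|\le\phi_0$. We set $\phi(x):=\phi_0(|x|/R)$. By (S4),
\begin{equation}\label{wen}
\int\phi\,j(u)\le CR^n .
\end{equation}
Let $K\ge1$ be a constant to be chosen, and let $R$ be large with respect to $K$. The constants denoted by $C$ do not depend on $K$ until the last step. We take a smooth function $\Lambda$ such that
$$R^{-3/2}\le\Lambda\le K/R,\qquad\Lambda=R^{-3/2}\mbox{ in }B_R,\qquad\Lambda=K/R\mbox{ outside }B_{2R}.$$

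{\emph{Step 1: choice of $G$.}} Let $\omega:=c_0^{-1}\int_{-1}^u\sqrt{2W}$, so that $0\le\omega\le1$. We have
$$c_0H(\na\omega)\le j(u),\qquad\omega(1-\omega)+|\omega-1_E|\le CW(u).$$
By the direct method, there is a set $G$ which minimizes
$$P_\phi(G)+\int\phi\Lambda\,|1_G-\omega|,\qquad\mbox{where }P_\phi(G):=\int_{\pa^*G}\phi\,H(\nu)\,d\cH^n .$$
This set is an $R^{-3/2}$-minimizer in $B_R$. We compare $G$ with the sets $\{\omega>t\}$ and average over $t\in(0,1)$. By the coarea formula and the identity $\int_0^1|1_{\{\omega>t\}}-\omega|\,dt=2\omega(1-\omega)$, we obtain
\begin{equation}\label{A}
c_0P_\phi(G)+c_0\int_{E\sd G}\phi\Lambda\le\int\phi\,j(u)+CKR^{n-1}.
\end{equation}
In particular $P_\phi(G)\le CR^n$.

{\emph{Step 2: a competitor with almost the same energy.}} Since $|1_G-\omega|=\omega+(1-2\omega)1_G$, the set $G$ is of the type considered in (R4). Where $\pa G$ is of class $C^2$, the Euler--Lagrange equation gives
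$$\Big|\sum_i\kappa_i\Big|\le C\,\frac{|\na\phi|}\phi+\Lambda\le\frac{CK}R .$$
Let $d$ be the signed distance from $\pa G$, positive in $G$, and let $v:=g(d)$. (If $\pa G$ is empty, we take $v\equiv\pm1$ accordingly.) Then $j(v)=g'(d)^2$ a.e.

Suppose that $x\in\pa G$ is a nearest point to some $y\notin\pa G$. Then $\pa G$ is touched at $x$ by a Wulff ball, so the blow-ups at $x$ have boundary in a half-space. By Lemma~\ref{lem:half} and (R4), $\pa G$ is of class $C^2$ near $x$. The map $(x,t)\mapsto x+t\na H(\nu(x))$, restricted to such points and to the corresponding values of $t$, thus covers $\RR^N\setminus\pa G$. We also have $\phi(x+t\na H(\nu))\le\phi(x)e^{C|t|/R}$. The area formula and \eqref{jac} give
\begin{equation}\label{B}
\int\phi\,j(v)\le P_\phi(G)\int_\RR g'(t)^2e^{CK|t|/R}\,dt\le c_0P_\phi(G)+CKR^{n-1}.
\end{equation}

{\emph{Step 3: minimality of $u$.}} For $r\ge3R$, we compare $u$ in $B_r$ with the function which equals $v$ in $B_{r-1}$ and interpolates linearly between $v$ and $u$ in $B_r\setminus B_{r-1}$. Since $\sqrt W$ is Lipschitz on $[-1,1]$ and $|u-v|^2\le C(W(u)+W(v)+1_{E\sd G})$, we get
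$$J(u;B_r)\le J(v;B_r)+C\int_{B_r\setminus B_{r-1}}\big(j(u)+j(v)+1_{E\sd G}\big).$$
We multiply by $-\frac{d}{dr}\phi_0(r/R)$ and integrate in $r$. In the last term, a point $x$ receives the weight $\phi_0(|x|/R)-\phi_0((|x|+1)/R)$. This is at most $\phi(x)/R$, and it vanishes in $B_{2R}$. By \eqref{wen} and \eqref{B},
\begin{equation}\label{C}
\int\phi\,j(u)\le\int\phi\,j(v)+\frac{C_1}R\int_{(E\sd G)\setminus B_{2R}}\phi+CR^{n-1},
\end{equation}
where $C_1$ does not depend on $K$.

We now choose $K:=1+C_1/c_0$ and add \eqref{A}, \eqref{B} and \eqref{C}. The integral over $(E\sd G)\setminus B_{2R}$ is absorbed by the left-hand side of \eqref{A}, and we are left with
$$c_0R^{-3/2}|(E\sd G)\cap B_R|\le CR^{n-1}.\qedhere$$
\end{proof}

\section{Proof of Theorems~\ref{thm:flat}, \ref{thm:low} and~\ref{thm:counter}}\label{sec:proofs}

Given a minimizer $u$, we let $E:=\{u>0\}$. For $x\in\Gamma$, we measure the flatness by
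$$\beta(x,r):=\min_{\Pi\ \mathrm{half\mbox{-}space}}r^{-N}|(E\sd\Pi)\cap B_r(x)| .$$
If $\beta(x,r)$ is small, $r$ is large and $\Pi$ is optimal, then the density estimates in (S4) give
\begin{equation}\label{near}
\dist(x,\pa\Pi)\le C\beta(x,r)^{1/N}r+r_0 .
\end{equation}

\begin{lem}[Improvement of flatness]\label{lem:improve}
There are $\eta,\ve_1\in(0,1)$ and $r_1,C_2>0$ such that, if $x\in\Gamma$, $r\ge r_1$ and $\beta(x,r)\le\ve_1$, then
$$\beta(x,\eta r)\le\tfrac12\beta(x,r)+C_2r^{-1/2}.$$
\end{lem}

\begin{proof}
We apply Proposition~\ref{prop:approx} in $B_r(x)$ and rescale this ball to $B_1$. Then $G$ becomes an $r^{-1/2}$-minimizer in $B_1$, which differs from the rescaled $E$ by a volume at most $Cr^{-1/2}$. For the optimal half-space $\Pi$,
$$|(G\sd\Pi)\cap B_1|\le\delta:=\beta(x,r)+Cr^{-1/2}.$$
If $\ve_1$ is small and $r_1$ is large, then (R2) applies, thanks to \eqref{near}. It gives a function $h$ with $\|h\|_{L^1}\le\delta$.

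By almost minimality, $|\dv(\na\Psi(\na h))|\le r^{-1/2}$ in the weak sense, where $\Psi(p):=H(-p,1)$ in the coordinates of (R2). We write $\na\Psi(\na h)-\na\Psi(0)=A\na h$, where $A$ is uniformly elliptic and bounded in $C^{1/2}$. The interior estimates for linear equations \cite[Chapter 8]{GT} yield
$$\|h\|_{C^{1,1/2}(\{|y'|<1/4\})}\le C\big(\|h\|_{L^1}+r^{-1/2}\big)\le C\delta .$$
Comparing $G$ with the subgraph of the tangent plane of $h$ at $0$, we get, for $\eta<1/4$,
$$\beta(x,\eta r)\le C\eta^{1/2}\delta+C\eta^{-N}r^{-1/2}.$$
It remains to choose $\eta$ such that $C\eta^{1/2}\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $e$ be the inner unit normal of the limit half-space. The interface $\Gamma$ is nonempty, since $u\not\equiv\pm1$. We enlarge $r_1$ so that $C_2r_1^{-1/2}\le\ve_1/2$.

Fix $x\in\Gamma$. By assumption, $\beta(x,R_i)\le\ve_1$ for large $i$. We iterate Lemma~\ref{lem:improve} downwards from the radius $R_i$. As long as $\eta^kR_i\ge r_1$, we find
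$$\beta(x,\eta^kR_i)\le2^{-k}\ve_1+2C_2(\eta^kR_i)^{-1/2}.$$
Given $r\ge r_1$, we choose $k$ with $\eta^{k+1}R_i<r\le\eta^kR_i$, so that $\beta(x,r)\le\eta^{-N}\beta(x,\eta^kR_i)$. Letting $i\to\infty$, we conclude that
\begin{equation}\label{decay}
\beta(x,r)\le Cr^{-1/2}\quad\mbox{for all }x\in\Gamma,\ r\ge r_1 .
\end{equation}

Let $e_{x,r}$ be the inner unit normal of an optimal half-space. By \eqref{near} and \eqref{decay}, for $r\ge C$ and $r'\in[r,2r]$, both optimal hyperplanes meet $B_{r/2}(x)$, and $|e_{x,r}-e_{x,r'}|\le Cr^{-1/2}$. Summing over dyadic radii, we see that $e_{x,r}$ converges as $r\to\infty$. The limit must be $e$, and $|e_{x,r}-e|\le Cr^{-1/2}$. Using \eqref{near} once more, we obtain
$$\epsilon(r):=\sup_{x\in\Gamma}\,r^{-N}\big|\big(E\sd\{y:\langle y-x,e\rangle>0\}\big)\cap B_r(x)\big|\longrightarrow0\quad\mbox{as }r\to\infty .$$

Let $e'$ be a unit vector with $s:=\langle e',e\rangle>0$, and let $x\in\Gamma$. The ball $B_{st}(x+te')$ is contained in $\{y:\langle y-x,e\rangle>0\}\cap B_{2t}(x)$. If $u(x+te')\le3/4$ and $st\ge r_0$, then (S4) gives $c(st)^N\le\epsilon(2t)(2t)^N$. This is impossible for $t\ge T$, with $T$ independent of $x$. In the same way, $u(x-te')<-3/4$ for $t\ge T$.

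Lemma~\ref{lem:slide} now gives $\pa_{e'}u\ge0$ whenever $\langle e',e\rangle>0$. By continuity, $\pa_{e'}u=0$ for all $e'\perp e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
By (S5), case (c) follows from (b). Let $u\not\equiv\pm1$ be a minimizer, and let $R_i\to\infty$. For every $L\ge1$, Proposition~\ref{prop:approx} in $B_{LR_i}$ shows that $E/R_i$ is $o(1)$-close in $L^1(B_L)$ to an $o(1)$-minimizer. By (R1), a subsequence of $E/R_i$ converges in $L^1_\loc$ to a minimal set $F$. By (S4), $0\in\pa F$.

If $N\le3$, then $F$ is a half-space by (R3) and (P). If $N=4$ and $\pa_4u\ge0$, the same is true by Lemma~\ref{lem:bern}. In both cases Theorem~\ref{thm:flat} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eucl}]
Suppose that there are counterexamples for norms $H_i$ converging to the Euclidean one. By Theorem~\ref{thm:flat}, their blow-downs $F_i$ are minimal sets for $H_i$, with $0\in\pa F_i$, which are not half-spaces. By (P), after a dilation, $|(F_i\sd\Pi)\cap B_1|>\ve_0$ for every half-space $\Pi$ with $0\in\pa\Pi$. Here $\ve_0$ does not depend on $i$.

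By (R1), a subsequence converges to a Euclidean minimal set which is not a half-space and has nonempty boundary. In cases (b) and (c), this set is monotone. This contradicts the classical Bernstein theorems, for minimal sets when $N\le7$ and for monotone minimal sets when $N\le8$; see \cite[Chapter 17]{Gi} and \cite{Sa}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
The norm \eqref{norm} decreases when a coordinate is set equal to zero. By slicing, a minimizer in $\RR^4$ or $\RR^5$ remains a minimizer when it is regarded as a function of more variables. It therefore suffices to prove (i) for $N=4$ and (ii) for $N=5$.
\medskip

{\emph{(i)}} Let $v_R$ minimize $J(\cdot\,;B_R)$ with boundary datum $g(d_0)$. We use the barriers of Lemma~\ref{lem:barrier}. For large $\la$ we have $U_\la<v_R$ in $\overline{B_R}$, and on $\pa B_R$ this inequality holds for all $\la\ge\la_0$. Decreasing $\la$ and using (S2), we get $U_{\la_0}\le v_R$. The function $-v_R(z,y)$ is a minimizer with the same datum. Hence
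$$U_{\la_0}(y,z)\le v_R(y,z)\le-U_{\la_0}(z,y).$$
Also $v_R(-x)$ is a minimizer with the same datum, and it agrees with $v_R$ at the origin. By (S3), $v_R$ is even.

Along a sequence $R\to\infty$, the functions $v_R$ converge to an even minimizer $v$ in $\RR^4$ which takes both signs. By (S5), $v$ is not one-dimensional. Note that $|v|<1$, by (S2).
\medskip

{\emph{(ii)}} We write points of $\RR^5$ as $(x,s)\in\RR^4\times\RR$, and set
$$\mu:=H(e_5),\qquad p_0:=\mu^{-1}g'\big(g^{-1}(v(0))\big)>0 .$$
We shall find a minimizer $u$, even in $x$, such that
\begin{equation}\label{goal}
\pa_su\ge0,\qquad u(0,0)=v(0),\qquad\pa_su(0,0)=p_0/2 .
\end{equation}
This proves (ii). Indeed, $\pa_su>0$ by (S2), and $\na_xu(0,0)=0$ by evenness. If $u$ were one-dimensional, then (S5) would give $u=g((s-s_0)/\mu)$, and hence $\pa_su(0,0)=p_0$.

{\emph{Step 1: a continuous family in a cylinder.}} Fix $R$ and let $Z:=B_R\times\RR$, where $B_R\subset\RR^4$. For $\theta\in(0,1]$, define
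$$\varphi_\theta(x,s):=g\big((1-\theta)\,g^{-1}(v(x))+\theta s/\mu\big).$$
This function has finite energy in $Z$, and the Poincar\'e inequality holds in $H^1_0(Z)$. So $J(\cdot\,;Z)$ has a minimizer $u_\theta$ in $\varphi_\theta+H^1_0(Z)$, with $|u_\theta|\le1$. Being uniformly continuous, $u_\theta$ tends to $\pm1$ as $s\to\pm\infty$.

If $\tilde u$ is another minimizer in this class, then (S3) gives $\tilde u(x,s)<u_\theta(x,s+t)$ for all $t>0$. Hence $u_\theta$ is unique and increasing in $s$, and $\pa_su_\theta>0$ by (S2). By uniqueness and (S1), $u_\theta$ is even in $x$ and depends continuously on $\theta$ in $C^1_\loc(Z)$. By uniqueness and (S5), $u_1=g(s/\mu)$.

Let $s_\theta$ be defined by $u_\theta(0,s_\theta)=v(0)$, and set $p(\theta):=\pa_su_\theta(0,s_\theta)$. Then $p$ is continuous on $(0,1]$, and $p(1)=p_0$.

{\emph{Step 2: $p(\theta)\to0$ as $\theta\to0$.}} Along a subsequence of any sequence $\theta\to0$, we have $\theta s_\theta/\mu\to\ell\in[-\infty,\infty]$, and the functions $u_\theta(x,s+s_\theta)$ converge locally to some $\bar u$. This limit is nondecreasing in $s$ and minimizes the energy in every finite part of $Z$. Its lateral datum is $g(g^{-1}(v)+\ell)$, and $\bar u(0,0)=v(0)$.

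The limits $\bar u^\pm(x)$ of $\bar u$ as $s\to\pm\infty$ minimize the energy in all finite parts of $Z$ as well. Comparing energies on long cylinders, we see that they minimize $J(\cdot\,;B_R)$, with datum $g(g^{-1}(v)+\ell)$. If $\ell>0$, then (S3) gives $\bar u^->v$, which contradicts $\bar u^-(0)\le v(0)$. The case $\ell<0$ is excluded in the same way. So $\ell=0$.

Extended by $v$ outside $B_R$, the functions $\bar u^\pm$ are then minimizers in $B_{2R}$ which agree with $v$ on an open set. By (S3), $\bar u^\pm=v$. Thus $\bar u$ does not depend on $s$, and $p(\theta)\to0$.

{\emph{Step 3: conclusion.}} For every $R$ there is $\theta=\theta(R)$ with $p(\theta)=p_0/2$. By (S1), along a sequence $R\to\infty$, the corresponding functions $u_\theta(x,s+s_\theta)$ converge in $C^1_\loc(\RR^5)$ to a minimizer which is even in $x$ and satisfies \eqref{goal}.
\end{proof}

\end{document}
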